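\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem*{theorem}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spec}{Spec}

\def\ra{\rightarrow}
\def\bq{{\mathbb Q}}
\def\bz{{\mathbb Z}}
\def\ql{\overline{\mathbb Q}_{\ell}}
\def\qp{\overline{\mathbb Q}_{p}}
\def\Ks{K^{\rm s}}
\def\bG{{\mathbf G}}
\def\bH{{\mathbf H}}
\def\fh{{\mathfrak h}}
\def\sE{{\mathscr E}}
\def\sS{{\mathscr S}}

\begin{document}

\title[A Hasse principle at a single prime]{A Hasse principle at a single prime for isogenies of abelian varieties over global function fields}
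\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ and $B$ be abelian varieties over a global function field $K$ of characteristic $p$ and let $v$ be a prime of $K$. We study when an isogeny between the $p$-divisible groups of $A$ and $B$ over the single completion $K_v$ forces $A$ and $B$ to be isogenous over $K_v$. We prove that it does for every $v$ if $A$ has full symplectic monodromy, or if no geometric factor of $A$ has potentially good reduction everywhere. For arbitrary $A$, it does for all $v$ in a set of positive density which depends only on $A$. We deduce cases of Tate's conjecture on homomorphisms over $K_v$ and over the separable closure of $K$. We also show that the crystalline cohomology of a smooth projective $K$-variety over one suitable formal disc determines its $\ell$-adic cohomology, up to semisimplification and a finite extension of $K$.
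\end{abstract}
\maketitle

\section{Statement of the main theorem}

Let $X$ be a smooth, projective and geometrically connected curve over a finite field $k=\mathbb F_q$ of characteristic $p$, with function field $K$. For a field $L$, we write $L^{\rm s}\subseteq\overline L$ for a separable and an algebraic closure and $G_L$ for $\Gal(L^{\rm s}/L)$. For a prime $v$ of $K$, we denote by $K_v$ the completion, by $\mathcal O_v$ its ring of integers, by $q_v$ the order of its residue field and by $F_v$ a geometric Frobenius element. Fix a prime number $\ell\neq p$. If $A$ is an abelian variety over $K$, let $A\{p\}$ be its $p$-divisible group, put $V_A=H^1(A_{\overline K},\ql)$, and let $\bG_A$ be the Zariski closure of the image of $G_K$ in ${\rm GL}(V_A)$.

In their study of the Hasse principle for a finite commutative $K$-group scheme $M$, Gonz\'alez-Avil\'es and Tan found that the map $H^1(\Ks,M)\ra H^1(K_v^{\rm s},M)$ in flat cohomology is injective for each individual prime $v$ \cite{GAT}, \S2. So one prime suffices to detect the inseparable part of a torsor. Here we ask whether one prime suffices to detect an abelian variety. The isogeny theorems of Zarhin and Mori \cite{MB}, Chapter XII, and of de Jong \cite{dJ}, Theorem 2.6, recover the isogeny class of $A$ from $V_A$ or from $A\{p\}$, but they need these objects over the whole of $K$. No $\ell$-adic statement at one prime is possible, since at a prime of good reduction the $G_{K_v}$-module $V_A$ depends only on the special fiber. The $p$-adic statement is also false for general abelian varieties over $K_v$ (see Section 4). We show that, under mild hypotheses, it becomes true when both varieties are defined over $K$.

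Call a prime $v$ {\it generic for $A$} if $A$ has good reduction at $v$, the Newton polygon of the reduction is that of $A$, and $F_v$ generates a Zariski dense subgroup of a maximal torus of $\bG_A$. The first two conditions exclude finitely many primes. By Serre's theorem on Frobenius tori \cite{Chin}, \S5, the generic primes have density $1/[\bG_A:\bG_A^{\circ}]>0$.

\begin{theorem}
Let $A$ and $B$ be abelian varieties over $K$ and let $v$ be a prime of $K$. Assume one of the following.
\begin{enumerate}
\item[(a)] There is no finite extension of $K$ over which $A$ has a nonzero abelian subvariety with good reduction at every prime.
\item[(b)] $\bG_A={\rm GSp}_{2g}$, where $g=\dim A$.
\item[(c)] $v$ is generic for $A$.
\end{enumerate}
If $A\{p\}$ and $B\{p\}$ are isogenous over $K_v$, then $A$ and $B$ are isogenous over $K_v$. In cases {\rm (a)} and {\rm (b)}, the same holds with $K_v$ replaced by any field extension $L$ of $K$ which does not contain the perfect closure of $K$.
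\end{theorem}

Nothing is assumed about $B$. In cases (a) and (b) the reduction at $v$ is arbitrary, and in case (c) the variety $A$ is arbitrary. The conclusion is of a global nature, because an isogeny $A\ra B$ over $K_v$ is defined over a finite separable extension of $K$ inside $K_v$. For instance, every non-isotrivial elliptic curve satisfies (a). Among elliptic curves over $K$, it is therefore determined up to isogeny and quadratic twist by its formal group at any one supersingular prime.

The proof rests on the theory of companions of L.~Lafforgue and Abe and on D'Addezio's proof of Crew's parabolicity conjecture \cite{DA23}. The closest earlier results known to us are the following. D'Addezio applied parabolicity in \cite{DA23} to the group $A(\Ks)[p^\infty]$, and D'Addezio and van Hoften computed the monodromy of an $F$-isocrystal over a formal neighborhood on which the slopes are constant \cite{DvH}. At primes of ordinary reduction, our question is related to the work of Chai \cite{Chai} and Jiang \cite{Jiang} on Tate-linear subvarieties. Tsuzuki recovers an irreducible overconvergent $F$-isocrystal on a curve from its piece of minimal slope \cite{Tsu}. Our situation is complementary to his: over $\Ks$ the isoclinic pieces of $A\{p\}$ become constant up to isogeny, and the information lies in the extensions between them.

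Section 2 contains the proof. Section 3 treats homomorphisms, finite group schemes, formal groups and the cohomology of arbitrary smooth projective varieties. Section 4 discusses the hypotheses.

\section{Proof of the main theorem}

We write $\Hom^0$ and $\End^0$ for $\Hom\otimes\bq$ and $\End\otimes\bq$. The first lemma uses the idea of \cite{GAT}, Lemma 2.1. It applies to $L=K_v$, which is separable over $K$.

\begin{lemma}\label{l:desc}
Let $L/K$ be a separable field extension, not necessarily algebraic, and embed $\Ks$ in $L^{\rm s}$. For abelian varieties $A$ and $B$ over $K$, we have
\begin{align*}
\Hom_L(A,B)&=\Hom_{\Ks}(A,B)^{G_L},\\
\Hom_L(A\{p\},B\{p\})&=\Hom_{\Ks}(A\{p\},B\{p\})^{G_L}.
\end{align*}
\end{lemma}
\begin{proof}
By Galois descent, it suffices to show that every homomorphism over $L^{\rm s}$ is defined over $\Ks$. For abelian varieties this is Chow's theorem. Let $\varphi\colon A\{p\}\ra B\{p\}$ be defined over $L^{\rm s}$. By the Dieudonn\'e--Manin classification, homomorphisms of $p$-divisible groups are unaffected by an extension of algebraically closed fields, so $\varphi$ is defined over $\overline K$. Hence, for each $m$, the restriction of $\varphi$ to $A_{p^m}$ is a point of the affine $K$-scheme $\underline{\Hom}(A_{p^m},B_{p^m})$ with coordinates in $\overline K\cap L^{\rm s}$. This field is $\Ks$, because $L^{\rm s}/K$ is separable.
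\end{proof}

The next four lemmas concern a more general setting, which will be needed in Section 3. Let $U_0\subseteq X$ be a dense open subscheme. By a {\it Weil representation} we mean a continuous semisimple $\ql$-representation $V$ of $\pi_1(U_0)$ with the following property: for some $i\geq 0$ and every closed point $y\in U_0$, the characteristic polynomial of $F_y$ has integer coefficients and its complex roots have absolute value $q_y^{i/2}$. These roots are then units at all finite places not above $p$. The basic example is $V_A$. Indeed, the theorem of Zarhin and Mori says that $V_A$ is semisimple and that
\begin{equation}\label{zar}
\Hom_K(A,B)\otimes\ql=\Hom_{G_K}(V_B,V_A).
\end{equation}

Let $\mathcal I$ be the set of field isomorphisms $\iota\colon\ql\ra\qp$. By \cite{Laf} and \cite{Abe}, each $\iota\in\mathcal I$ defines a bijection from the isomorphism classes of semisimple lisse Weil $\ql$-sheaves on $U_0$ to those of semisimple overconvergent $F$-isocrystals on $U_0$ with coefficients in $\qp$. The image of a sheaf is called its {\it $\iota$-companion}. The bijection preserves irreducibility, and it is characterized by the condition that $\iota$ match the characteristic polynomials of Frobenius at all closed points. In particular, it respects direct sums, tensor products and duals.

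The companion $D$ of a Weil representation $V$ does not depend on $\iota$. Let $U\subseteq U_0$ be the dense open set on which the Newton polygon of $D$ is the generic one. Over $U$, the convergent $F$-isocrystal underlying $D$ has an increasing slope filtration with isoclinic graded pieces \cite{Ked}, \S\S3--4. Such a filtration is inherited by tensor constructions and by their direct summands.

Let $\bG$ be the Zariski closure of the image of $\pi_1(U_0)$ in ${\rm GL}(V)$. It is reductive. {\it Until the end of Proposition \ref{p:str}, we assume that $\bG$ is connected and we fix a point $x\in U(k)$.} Both can be arranged by a finite separable extension of $K$. Let $t\in\bG$ be the semisimple part of $F_x$ and let $T$ be the Zariski closure of the group generated by $t$. Let $\bG^\dagger\subseteq{\rm GL}(D_x)$ be the Tannaka group of the overconvergent $F$-isocrystal $D$, and let $\Phi\in\bG^\dagger$ be the Frobenius of the fiber $D_x$. The following comparison is known (see \cite{Chin}, \cite{Dr} and \cite{DA20}). We recall the argument.

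\begin{lemma}\label{l:comp}
For each $\iota\in\mathcal I$, there exists an isomorphism $\bG\otimes_\iota\qp\simeq\bG^\dagger$ which takes $t$ to the semisimple part of $\Phi$. Under it, every representation of $\bG$ becomes isomorphic to the fiber at $x$ of its $\iota$-companion.
\end{lemma}
\begin{proof}
Both groups are reductive, and their irreducible representations are the constituents of the tensor constructions on $V$ and on $D$. Passing to companions thus gives an isomorphism between their Grothendieck semirings which preserves irreducibility. A reductive group is disconnected if, and only if, it has a nontrivial irreducible representation whose tensor powers involve only finitely many irreducible representations. Hence $\bG^\dagger$ is connected. For connected reductive groups, such an isomorphism of semirings is induced by an isomorphism of groups \cite{KLV}, Theorem 1.2. The image of $t$ and the semisimple part of $\Phi$ have the same trace in every representation, so they are conjugate. It remains to compose with an inner automorphism.
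\end{proof}

Let $\ord_q$ be the valuation of $\qp$ with $\ord_q(q)=1$. The homomorphism $\chi\mapsto\ord_q\iota\chi(t)$ on the character group of $T$ is a rational cocharacter $\nu_\iota$ of $\bG$. We call its weights on a representation $W$ of $\bG$ the {\it $\iota$-slopes} of $W$. They are the slopes of the $\iota$-companion of $W$ at $x$, and therefore at every closed point of $U$. Let $R_\iota\subseteq\bG$ be the unipotent subgroup whose Lie algebra is the sum of the negative weight spaces of $\nu_\iota$. It is the unipotent radical of the parabolic subgroup which stabilizes the slope filtration.

By a {\it factor} of $\bG$ we mean a connected, almost simple, normal subgroup $\bH$ of the derived group $\bG^{\rm der}$. We say that $\bH$ is {\it $\iota$-compact} if all $\iota$-slopes of $\fh=\Lie\bH$ are zero. Let $\bH_\iota$ be the product of the factors which are not $\iota$-compact. This is the smallest normal subgroup of $\bG$ containing $R_\iota$. Part (i) of the next lemma is a familiar application of Kronecker's theorem (compare \cite{Kos}).

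\begin{lemma}\label{l:kron}
{\rm (i)} Every factor of $\bG$ is contained in $\bH_\iota$ for some $\iota\in\mathcal I$.

{\rm (ii)} A character of $\bG$ which has finite order on the decomposition group of some prime of $K$ is trivial.
\end{lemma}
\begin{proof}
(i) Let $\bH$ be a factor and let $y\in U$ be a closed point. The eigenvalues of $F_y$ on $\fh\subseteq\End(V)$ are quotients of eigenvalues on $V$. So they are algebraic numbers of degree at most $(\dim V)^2$, and they have absolute value $1$ at every place not above $p$. If $\bH$ is $\iota$-compact for all $\iota$, they have absolute value $1$ above $p$ as well. They are then $n$-th roots of unity, for an integer $n$ independent of $y$. By Chebotarev's theorem, the trace of $g^n$ on $\fh$ equals $\dim\fh$ for all $g\in\bG$. This fails on a maximal torus of $\bH$.

(ii) By class field theory \cite{Del}, 1.3.4, a power of the character factors through $G_k$. The image of a decomposition group in $G_k$ has finite index, so the character has finite order. It is trivial because $\bG$ is connected.
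\end{proof}

Fix an algebraically closed field $\Omega$ containing $\qp$ and the Witt ring $W(\overline k)$. Given $\iota$, we write $V_\Omega=V\otimes_\iota\Omega$ and regard all of the above groups as groups over $\Omega$. Let
$$
\pi_\iota\colon\End(V_\Omega)\ra\End(V_\Omega)^{\bH_\iota}
$$
be the $\bG$-equivariant projection onto the invariants of $\bH_\iota$.

\begin{lemma}\label{l:proj}
Let $\iota\in\mathcal I$.
\begin{enumerate}
\item[(i)] If $E$ is an irreducible representation of $\bG$, then $\nu_\iota$ acts on $E^{R_\iota}$ through the least $\iota$-slope of $E$. If $\bH_\iota$ acts nontrivially on $E$, then $E$ has at least two distinct $\iota$-slopes.
\item[(ii)] The restriction of $\pi_\iota$ to $\End(V_\Omega)^{R_\iota}$ is a ring homomorphism with nilpotent kernel.
\item[(iii)] Suppose that $V=V_1\oplus V_2$ and that there exists an $R_\iota$-equivariant isomorphism $\psi\colon V_{1,\Omega}\ra V_{2,\Omega}$. Then there exists an $\bH_\iota$-equivariant isomorphism $V_{1,\Omega}\ra V_{2,\Omega}$, which commutes with $t$ if $\psi$ does.
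\end{enumerate}
\end{lemma}
\begin{proof}
(i) A nonzero weight space of $\nu_\iota$ in $E^{R_\iota}$ is stable under the parabolic subgroup. It therefore generates $E$ under the Lie algebra of the opposite unipotent radical. This Lie algebra raises weights, which gives the first assertion. If $E$ has only one slope, then $R_\iota$ acts trivially on $E$, and so does $\bH_\iota$.

(ii) Let $E$ be irreducible with nontrivial action of $\bH_\iota$, and let $m<m'$ be its least and greatest slopes. By (i), $E^{R_\iota}$ has weight $m$ and $(E^\vee)^{R_\iota}$ has weight $-m'$. These two spaces are thus orthogonal. Now decompose $\End(V_\Omega)$ into irreducible representations and consider the $\bG$-invariant form $(a,b)\mapsto{\rm tr}(ab)$. Two summands are either orthogonal or dual to each other under this form. It follows that the kernel $\mathfrak n$ of $\pi_\iota$ on the algebra $\End(V_\Omega)^{R_\iota}$ is orthogonal to the whole of this algebra. On the other hand, the form is nondegenerate on the subalgebra $\End(V_\Omega)^{\bH_\iota}$, which is complementary to $\mathfrak n$. Hence $\mathfrak n$ is the kernel of the trace form on $\End(V_\Omega)^{R_\iota}$. In characteristic zero, this kernel is a nilpotent two-sided ideal.

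(iii) The element $u=\psi+\psi^{-1}$ of $\End(V_\Omega)^{R_\iota}$ satisfies $u^2=1$ and $ue_1u=e_2$, where $e_j$ is the projector onto $V_{j,\Omega}$. By (ii), $\pi_\iota(u)$ satisfies the same relations. Since $\pi_\iota$ is $\bG$-equivariant, $\pi_\iota(u)$ commutes with $t$ if $u$ does.
\end{proof}

A single $\iota$ gives no information about the $\iota$-compact factors. The next lemma recovers them by letting $\iota$ vary.

\begin{lemma}\label{l:gen}
Suppose that $V=V_1\oplus V_2$ and that $T$ is a torus which maps onto a maximal torus of the image of $\bG$ in ${\rm GL}(V_1)$. Suppose further that, for every $\iota\in\mathcal I$, some isomorphism $V_{1,\Omega}\ra V_{2,\Omega}$ commutes with $R_\iota$ and with $t$. Then $V_1\simeq V_2$.
\end{lemma}
\begin{proof}
Let $S$ be a maximal torus of $\bG$ containing $T$ and let $\iota\in\mathcal I$. By Lemma \ref{l:proj}(iii), $V_{1,\Omega}$ and $V_{2,\Omega}$ are isomorphic representations of the group $\bH_\iota T$. This group acts faithfully on $V_\Omega$, hence on $V_{1,\Omega}$. Thus the torus $(S\cap\bH_\iota)T$ embeds in the image of $\bG$ in ${\rm GL}(V_1)$. Since the image of $T$ is already a maximal torus there, we get $S\cap\bH_\iota\subseteq T$.

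By Lemma \ref{l:kron}(i), $T$ now contains $S\cap\bH$ for every factor $\bH$, and so it contains $S\cap\bG^{\rm der}$. By Lemma \ref{l:kron}(ii), $T$ maps onto $\bG/\bG^{\rm der}$. Therefore $T=S$. The representations $V_1$ and $V_2$ of the connected reductive group $\bG$ agree on a maximal torus, so they are isomorphic.
\end{proof}

We now take $V=V_C$, where $C$ is an abelian variety over $K$, and we let $U_0$ be its locus of good reduction. The rational contravariant Dieudonn\'e crystal of $C$ over $U_0$ is overconvergent \cite{Et} and is semisimple as an overconvergent $F$-isocrystal \cite{Pal}. It has the same characteristic polynomials of Frobenius as $V$. After extension of scalars to $\qp$, it is therefore the companion $D$. The elements $F_x$ and $\Phi$ are semisimple. Given $\iota$, Lemma \ref{l:comp} lets us identify $V_\Omega$ with $D_x\otimes\Omega$ as a representation of $\bG$, in such a way that $t=\Phi$. If $C$ is given as a product, we make this identification factor by factor. Put
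$$
\sE=\End^0_{\Ks}(C\{p\})\quad\text{and}\quad\sS=\End^0_{\Ks}(C)\otimes\bq_p.
$$
Then $\sE$ is a finite-dimensional $\bq_p$-algebra and $\sS$ is a semisimple subalgebra of it. Since $\bG$ is connected, all endomorphisms of $C$ over $\Ks$ are defined over $K$.

We will use the parabolicity theorem \cite{DA23}, Theorem 1.1.1, in the following form. Let $\bG^{\rm geo}\subseteq\bG^\dagger$ be the Tannaka group of the overconvergent isocrystal underlying $D$. Then the Tannaka group of the underlying convergent isocrystal on $U$ is the stabilizer of the slope filtration in $\bG^{\rm geo}$. The subgroup $\bG^{\rm geo}$ is normal in $\bG^\dagger$ with commutative quotient \cite{DA20}, so it contains $R_\iota$. Consequently, {\it the fiber at $x$ of every convergent subisocrystal of $\underline{\End}(D)|_U$ is stable under $R_\iota$.}

\begin{lemma}\label{l:spec}
Let $\iota\in\mathcal I$. Specialization at a prime of $\Ks$ above $x$ defines an injective anti-homomorphism of $\Omega$-algebras
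$$
s\colon\sE\otimes_{\bq_p}\Omega\ra\End(V_\Omega)^{R_\iota},
$$
whose image has weight zero for $\nu_\iota$. If $\varphi\in\sE$ is fixed by the decomposition group of that prime, then $s(\varphi)$ commutes with $t$.
\end{lemma}
\begin{proof}
Let $\mathscr C$ be the abelian scheme over $U$ extending $C$, and let $\mathscr D$ be its rational Dieudonn\'e crystal. By Dieudonn\'e theory, $\sE$ embeds $G_K$-equivariantly in the space of Frobenius-invariant vectors of $\underline{\End}(\mathscr D)$ over $\overline K$. The slope filtration splits uniquely over $\overline K$. So this space is the Galois representation attached to the graded piece of slope zero, which is a unit-root $F$-isocrystal on $U$. Hence $G_K$ acts continuously on the lattice $\sE_0=\End_{\Ks}(C\{p\})$ through $\pi_1(U)$.

By \'etale descent at each finite level, we can thus form the twist $\sE_0\otimes_{\bz_p}\mathscr C\{p\}$, which is a $p$-divisible group over $U$. Evaluation is Galois-equivariant, so it defines a $K$-homomorphism from the generic fiber of this twist to $C\{p\}$. Homomorphisms between the generic fibers of $p$-divisible groups over a discrete valuation ring of characteristic $p$ extend uniquely \cite{dJ}, Corollary 1.2. We therefore obtain a homomorphism
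$$
\sE_0\otimes_{\bz_p}\mathscr C\{p\}\ra\mathscr C\{p\}
$$
over $U$. The Dieudonn\'e functor \cite{BBM} turns it into a morphism of convergent $F$-isocrystals $\mathscr H\ra\underline{\End}(\mathscr D)$, where $\mathscr H$ is the unit-root $F$-isocrystal attached to $\sE$. This morphism is injective. Indeed, injectivity can be checked over $\overline K$, where Frobenius-invariant vectors which are independent over $\bq_p$ remain independent over $W(\overline K)[1/p]$.

Define $s$ by taking the fiber at a geometric point above $x$ and extending scalars to $\Omega$. It sends $\varphi\in\sE_0$ to the map induced by the specialization of $\varphi$ on the Dieudonn\'e module. Its image has slope zero and, by parabolicity, is stable under $R_\iota$. For $r\in R_\iota$, the operator $r-1$ takes vectors of weight zero to sums of vectors of negative weight. So $R_\iota$ fixes the image pointwise. Finally, if $\varphi$ is fixed by the decomposition group, then its specialization is defined over $k$ and commutes with $\Phi=t$.
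\end{proof}

Suppose that $C$ is semistable at a prime $w$. Inertia at $w$ then acts on $V$ through the exponential of a nilpotent element $N_w\in\Lie\bG^{\rm der}$, and $F_wN_wF_w^{-1}=q_w^{-1}N_w$. Moreover $N_wV=\Lambda_w\otimes\ql$, where $\Lambda_w$ is a lattice which is functorial in $C$ and on which the decomposition group acts through a finite quotient. The lattice $\Lambda_w$ is zero exactly when the reduction at $w$ is good. See \cite{SGA7}.

\begin{lemma}\label{l:bad}
Assume that $C$ is semistable at every prime.
\begin{enumerate}
\item[(i)] If $N_w$ has a nonzero component in the Lie algebra $\fh$ of a factor, then $\fh$ has an $\iota$-slope $\leq -1$ for every $\iota$. In particular, $N_w\in\Lie\bH_\iota$ for all $w$ and $\iota$.
\item[(ii)] $C$ satisfies hypothesis {\rm (a)} of the main theorem if, and only if, on each irreducible constituent of $V$ some $N_w$ is nonzero.
\item[(iii)] If $C$ satisfies {\rm (a)}, then $\End(V)^{\bH_\iota}=\End(V)^{\bG}$ for every $\iota$.
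\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $m$ be the least $\iota$-slope of $\fh$. The curve $U$ is affine, since $w\notin U$. The closure of the image of the geometric fundamental group contains $\bG^{\rm der}$, so $\fh$ has no geometric coinvariants. The trace formula therefore reads
$$
\prod_{y\in U}\det\big(1-z^{\deg y}F_y\mid\fh\big)^{-1}=\det\big(1-zF\mid H^1_c(U_{\overline k},\fh)\big).
$$
The slopes are the same at all $y\in U$. So, after applying $\iota$, the coefficient of $z^n$ on the left has $\ord_q\geq mn$. Thus every eigenvalue $\alpha$ of $F$ on $H^1_c$ satisfies $\ord_q\iota\alpha\geq m$. The direct sum of the inertia invariants of $\fh$ at the geometric points above $w$ injects into $H^1_c$, because $\fh$ has no geometric invariants. The component of $N_w$ in $\fh$ is an inertia invariant on which $F_w$ acts by $q_w^{-1}$. Hence some $\alpha$ has $\ord_q\iota\alpha=-1$, and $m\leq -1$.

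(ii) The simple isogeny factors of $C$ are geometrically simple, and semistable bad reduction persists in finite extensions. So (a) says that each simple factor $C'$ has bad reduction at some prime $w$. This clearly follows from the condition in the statement. Conversely, let $Z$ be the center of $\End^0(C')$, which is a number field. By \eqref{zar}, the isotypic components of $V_{C'}$ are the eigenspaces of the embeddings $Z\ra\ql$. If $C'$ has bad reduction at $w$, then $N_wV_{C'}$ is obtained by extension of scalars from a nonzero $Z$-vector space. It therefore meets each of these eigenspaces.

(iii) Let $W$ be an irreducible constituent of $V$. As a representation of $\Lie\bG^{\rm der}$, it is a tensor product of irreducible representations $W_{\bH}$ of the Lie algebras of the factors $\bH$. Write $\nu_\iota$ as a sum of a central rational cocharacter and of rational cocharacters of the factors. Let $d_\iota(\bH)$ be the difference between the greatest and the least weight of the $\bH$-component on $W_{\bH}$. The slopes of $V$ lie in $[0,1]$, so
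$$
\sum_{\bH}d_\iota(\bH)\leq 1.
$$
If $W_{\bH}$ is nontrivial, then $\fh\subseteq\End(W_{\bH})$, and $d_\iota(\bH)$ is at least the absolute value of every $\iota$-slope of $\fh$.

By (i) and (ii), there is a factor $\bH_0$ with $d_\iota(\bH_0)\geq 1$ for all $\iota$. Any other factor acting nontrivially on $W$ would be $\iota$-compact for all $\iota$, contrary to Lemma \ref{l:kron}(i). Hence $\bH_0$ is the only factor acting nontrivially on $W$. Every factor acts nontrivially on some constituent, so $\bH_\iota=\bG^{\rm der}$ for all $\iota$.

It remains to show that two constituents $W$ and $W'$ which are isomorphic under $\bG^{\rm der}$ are isomorphic. We have $W'\simeq W\otimes\chi$ for a character $\chi$ of $\bG$. Choose $w$ with $N_wW\neq 0$. The decomposition group at $w$ acts through finite quotients on $N_wW$ and on $N_wW'\simeq N_wW\otimes\chi$. By Lemma \ref{l:kron}(ii), $\chi$ is trivial.
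\end{proof}

\begin{proposition}\label{p:str}
Assume that $\End(V)^{\bH_\iota}=\End(V)^{\bG}$ for some $\iota\in\mathcal I$. Then
$$
\sE=\sS\oplus{\rm Rad}(\sE),
$$
where ${\rm Rad}(\sE)$ is the Jacobson radical. If, in addition, the center of $\End^0(C)$ is a product of totally real fields, then $\sE=\sS$.
\end{proposition}
\begin{proof}
By Lemmas \ref{l:proj}(ii) and \ref{l:spec}, $\pi_\iota\circ s$ is an anti-homomorphism with nilpotent kernel from $\sE\otimes\Omega$ to $\End(V_\Omega)^{\bG}$. The latter algebra has dimension $\dim\sS$ by \eqref{zar}. Hence $\dim\sE/{\rm Rad}(\sE)\leq\dim\sS$. Since $\sS$ is semisimple, it meets ${\rm Rad}(\sE)$ trivially. The first assertion follows.

Under the additional hypothesis, the Rosati involution is trivial on the center of $\End^0(C)$. The form defined by a polarization is then nondegenerate on each isotypic component of $V$. The connected center of $\bG$ thus acts on each of these components by a square root of the multiplier character. The character group of a torus is torsion-free, so the connected center acts on $V$ by scalars. Every irreducible constituent $E$ of $\End(V)$ consequently has trivial determinant, and the sum of its slopes is zero. If $\bH_\iota$ acts nontrivially on $E$, then $E^{R_\iota}$ has negative weight by Lemma \ref{l:proj}(i). The image of $s$ has weight zero, so it lies in $\End(V_\Omega)^{\bH_\iota}$. This gives $\dim\sE\leq\dim\sS$.
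\end{proof}

We can now prove the main theorem. Put $C=A\times B$, so that $V=V_A\oplus V_B$.

\begin{proof}[Proof in cases {\rm (a)} and {\rm (b)}]
Let $n$ be the largest integer with $K^{1/p^n}\subseteq L$. Replacing $K$ by $K^{1/p^n}$ affects neither (a) nor (b), so we may assume that $K^{1/p}\not\subseteq L$. Since $[K^{1/p}:K]=p$, the extension $L/K$ is then separable. By Lemma \ref{l:desc}, the given isogeny is a $G_L$-invariant isogeny $\varphi\colon A\{p\}\ra B\{p\}$ over $\Ks$. In particular, $\dim A=\dim B$.

We claim that $\sE=\sS\oplus{\rm Rad}(\sE)$. The claim concerns only $C_{\Ks}$. In proving it, we may therefore replace $K$ by a finite separable extension and assume that $\bG$ is connected, that $C$ is semistable and that $U(k)\neq\emptyset$. For any $\iota$, the involution $s(\varphi+\varphi^{-1})$ commutes with $R_\iota$ and exchanges $V_{A,\Omega}$ and $V_{B,\Omega}$. By Lemma \ref{l:proj}(iii),
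\begin{equation}\label{iso}
V_A\simeq V_B\quad\text{as representations of $\bH_\iota$, for every $\iota\in\mathcal I$.}
\end{equation}

Assume (a), and fix $\iota$. The restriction to $\bH_\iota$ of an irreducible representation of $\bG$ is isotypic. By \eqref{iso}, each constituent $W$ of $V_B$ has the same $\bH_\iota$-type as some constituent $W'$ of $V_A$. By Lemma \ref{l:bad}(ii), applied to $A$, some $N_w$ is nonzero on $W'$. Since $N_w\in\Lie\bH_\iota$, it is nonzero on $W$ too. Hence $C$ satisfies (a), and the claim follows from Lemma \ref{l:bad}(iii) and Proposition \ref{p:str}.

Assume (b). Some factor of $\bG$ maps onto ${\rm Sp}_{2g}\subseteq\bG_A$. By Lemma \ref{l:kron}(i), it lies in $\bH_\iota$ for some $\iota$. Then $V_A$ is irreducible under $\bH_\iota$, and \eqref{iso} shows that $V_B\simeq V_A\otimes\chi$ for a character $\chi$ of $\bG$. Both $V_A$ and $V_B$ have determinant $\ql(-g)$. So $\chi^{2g}=1$, and $\chi=1$ because $\bG$ is connected. Thus $\End(V)^{\bH_\iota}$ and $\End(V)^{\bG}$ both have dimension $4$, and the claim again follows from Proposition \ref{p:str}.

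We return to the original field $K$. Both $\sS$ and ${\rm Rad}(\sE)$ are stable under $G_K$. The projection $\sE\ra\sS$ is therefore a $G_K$-equivariant ring homomorphism, and it fixes the idempotents which define $A$ and $B$. By Lemma \ref{l:desc}, it takes $\varphi$ and $\varphi^{-1}$ to mutually inverse elements of $\Hom^0_L(A,B)\otimes\bq_p$ and $\Hom^0_L(B,A)\otimes\bq_p$. For $f\in\Hom^0_L(A,B)$, consider the linear map
$$
\Hom^0_L(B,A)\ra\End^0_L(A),\qquad h\mapsto h\circ f.
$$
Its bijectivity is a Zariski open condition on $f$, and we have found a $\bq_p$-point at which the condition holds. It thus holds at some rational point $f$. This $f$ has a left inverse, so a multiple of it is an isogeny $A\ra B$ over $L$.
\end{proof}

\begin{proof}[Proof in case {\rm (c)}]
The group $A\{p\}$ extends to a $p$-divisible group over $\mathcal O_v$. Dividing the extension by the schematic closure of the kernel of the given isogeny $\varphi$, we see that $B\{p\}$ extends as well. By de Jong's criterion \cite{dJ}, 2.5, $B$ has good reduction at $v$. The $p$-divisible groups of the two reductions are isogenous over the residue field. So $F_v$ has the same characteristic polynomial on $V_A$ and on $V_B$, and it is semisimple on both. The Newton polygons of $A$ and $B$ agree at $v$ and at the generic point, whence $v\in U$.

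The closure $T$ of the group generated by $F_v$ in $\bG$ now projects isomorphically onto a maximal torus of $\bG_A$. In particular, $T$ is connected and $F_v\in\bG^\circ$. Let $K'$ be the compositum of the fixed field of the kernel of $G_K\ra\bG/\bG^\circ$ and the constant field extension of degree $\deg v$. Then $K'\subseteq K_v$. Replacing $K$ by $K'$, we may assume that $\bG$ is connected and that $v\in U(k)$. We take $x=v$.

By Lemma \ref{l:desc}, $\varphi$ is defined over $\Ks$ and is fixed by the decomposition group at $v$. For every $\iota$, Lemma \ref{l:spec} shows that $s(\varphi+\varphi^{-1})$ induces an isomorphism $V_{A,\Omega}\ra V_{B,\Omega}$ which commutes with $R_\iota$ and with $t$. Lemma \ref{l:gen} yields $V_A\simeq V_B$. By \eqref{zar}, $A$ and $B$ are isogenous over $K'$, and hence over $K_v$.
\end{proof}

\section{Applications}

We begin with Tate's conjecture on homomorphisms. De Jong proved its $p$-adic form over finitely generated fields \cite{dJ}, Theorem 2.6. The following statement covers fields such as $K_v$, $\Ks$ and $K_v^{\rm s}$. It applies, for example, to any two non-isotrivial elliptic curves.

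\begin{proposition}\label{p:tate}
Let $A$ and $B$ be abelian varieties over $K$ which both satisfy hypothesis {\rm (a)}. Assume that the centers of $\End^0_{\Ks}(A)$ and $\End^0_{\Ks}(B)$ are products of totally real fields. Let $L$ be a field extension of $K$ which does not contain the perfect closure of $K$. Then the canonical map
$$
\Hom_L(A,B)\otimes\bz_p\ra\Hom_L(A\{p\},B\{p\})
$$
is an isomorphism.
\end{proposition}
\begin{proof}
Over any field, the map is injective with torsion-free cokernel. So it suffices to prove that it is surjective after inverting $p$. As before, we may assume that $L/K$ is separable. The variety $C=A\times B$ satisfies (a), and the center of $\End^0_{\Ks}(C)$ is a product of totally real fields. Lemma \ref{l:bad}(iii) and Proposition \ref{p:str}, applied over a finite separable extension of $K$, give $\sE=\sS$. Now take $G_L$-invariants and use Lemma \ref{l:desc}.
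\end{proof}

\begin{remark}
Suppose that $A$ and $B$ are as in the proposition and have good reduction at $v$. Then a $\bz_p$-linear combination of homomorphisms between the reductions which lifts to the $p$-divisible groups over $\mathcal O_v$ is a $\bz_p$-linear combination of homomorphisms which lift to the abelian schemes. This is a variational Tate statement with $p$-adic coefficients. Lazda and P\'al have shown that such statements fail for general smooth projective schemes over a power series ring \cite{LP}.
\end{remark}

For finite group schemes, the main theorem takes the following form.

\begin{corollary}
Let $A$ satisfy {\rm (a)} or {\rm (b)}, and let $B$ be an abelian variety over $K$ which is not isogenous to $A$ over $\Ks$. Then there exists an integer $m$ such that, for every prime $v$, the group schemes $A_{p^m}$ and $B_{p^m}$ are not isomorphic over $K_v^{\rm s}$.
\end{corollary}
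\begin{proof}
Fix embeddings $\Ks\subseteq K_v^{\rm s}$ and put $H_m=\underline{\Hom}(A_{p^m},B_{p^m})$. If $n$ is large in terms of $m$, every element in the image of $H_n(\overline K)\ra H_m(\overline K)$ comes from a homomorphism $A\{p\}\ra B\{p\}$ over $\overline K$. This is \cite{Vas}, Theorem 5.1.1, applied to $A\{p\}\times B\{p\}$. The image of the morphism $H_n\ra H_m$ is thus a finite set of closed points.

Suppose that the corollary fails. For $n\geq m$, let $\Sigma_{m,n}$ be the set of restrictions to level $m$ of the isomorphisms $A_{p^n}\ra B_{p^n}$ which are defined over some $K_v^{\rm s}$. Since $\overline K\cap K_v^{\rm s}=\Ks$, for large $n$ this is a nonempty finite subset of $H_m(\Ks)$, and it decreases with $n$. Its limit $\Sigma_m$ is nonempty and finite, and restriction maps $\Sigma_{m+1}$ to $\Sigma_m$. An element of $\varprojlim\Sigma_m$ is an isomorphism $A\{p\}\ra B\{p\}$ over $\Ks$. This contradicts the main theorem for $L=\Ks$.
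\end{proof}

\begin{corollary}
Let $A$ satisfy {\rm (a)} or {\rm (b)}, and let $v$ be a prime at which $A$ has good reduction of $p$-rank zero. Let $B$ be an abelian variety over $K$ with good reduction at $v$. If the formal groups of $A$ and $B$ over $\mathcal O_v$ are isogenous, then $A$ and $B$ are isogenous over $K_v$.
\end{corollary}
\begin{proof}
Both formal groups have dimension $g=\dim A$ and height $2g$. So the $p$-divisible groups of $A$ and $B$ over $\mathcal O_v$ are connected, and they are the ones attached to the formal groups by \cite{Tate}, \S2.2. The main theorem applies.
\end{proof}

Finally, case (c) extends to the cohomology of arbitrary varieties. Let $Y_1$ and $Y_2$ be smooth projective schemes over a dense open subscheme $U_0\subseteq X$, and fix $i\geq 0$. For $j=1,2$, let $V_j$ be the semisimplification of $H^i((Y_j)_{\overline K},\ql)$. This is a Weil representation by Deligne's theorem \cite{Del}. Let $M_j$ be the $i$-th relative crystalline cohomology of $Y_j/U_0$ with $p$ inverted. It is an overconvergent $F$-isocrystal \cite{MT}, with the same characteristic polynomials of Frobenius as $V_j$ \cite{KM}. Call $v\in U_0$ {\it generic for $V_1$} if $M_1$ has its generic Newton polygon at $v$, and the semisimple part of $F_v$ generates a dense subgroup of a maximal torus in the Zariski closure of the image of $G_K$ in ${\rm GL}(V_1)$. By Serre's theorem, these primes again have positive density.

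\begin{proposition}
Let $v\in U_0$ be generic for $V_1$. If the restrictions of $M_1$ and $M_2$ to $\spec\mathcal O_v$ are isomorphic $F$-isocrystals, then $V_1$ and $V_2$ are isomorphic over a finite extension of $K$ contained in $K_v$.
\end{proposition}
\begin{proof}
Put $V=V_1\oplus V_2$ and $M=M_1\oplus M_2$. The hypothesis implies that $M_1$ and $M_2$ have the same characteristic polynomial of Frobenius at $v$ and the same generic Newton polygon. As in case (c), we conclude that $v\in U$ and that $T$ projects isomorphically onto a maximal torus of the image of $\bG$ in ${\rm GL}(V_1)$. After a finite extension inside $K_v$, we may assume that $\bG$ is connected and that $x=v$ is $k$-rational.

Extend the coefficients of $M$ to $\qp$. Let $\widetilde\bG$ be its Tannaka group at $v$ and let $\bG^{\rm geo}$ be that of the underlying overconvergent isocrystal. Since $M$ is pure, this isocrystal is semisimple (\cite{AC}, \cite{DA20}). So $\bG^{\rm geo}$ is a reductive normal subgroup of $\widetilde\bG$ with commutative quotient. Choose a Levi subgroup of $\widetilde\bG$ which contains $\bG^{\rm geo}$ and the semisimple part of the Frobenius of $M_v$. It maps isomorphically onto the Tannaka group $\bG^\dagger$ of the semisimplification $D$ of $M$, and $D$ is the companion of $V$. For each $\iota$, Lemma \ref{l:comp} thus identifies the Levi subgroup with $\bG$, the fiber $M_{j,v}$ with $V_j\otimes_\iota\qp$, and the semisimple part of Frobenius with $t$.

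By parabolicity, $R_\iota$ is the unipotent radical of the Tannaka group of the convergent isocrystal underlying $M|_U$. We now apply \cite{DvH}, Theorem II. For an overconvergent $F$-isocrystal with constant Newton polygon and semisimple underlying isocrystal, it identifies this unipotent radical with the Tannaka group of the isocrystal restricted to the complete local ring at a rational point. The fiber of the given isomorphism therefore commutes with $R_\iota$. It commutes with Frobenius, and hence with $t$. Lemma \ref{l:gen} completes the proof.
\end{proof}

\section{Concluding remarks}

It is essential that $B$ be defined over a global field. Let $E$ be a non-isotrivial elliptic curve over $K$ with good ordinary reduction at $v$. Over $\mathcal O_v$, the group $E\{p\}$ is an extension of an \'etale group by a multiplicative group, with nontrivial Serre--Tate parameter. Multiplying the extension class by $a\in\bz_p^\times$ does not change the isomorphism class of the middle term. By the Serre--Tate theorem, we get in this way uncountably many $j$-invariants of elliptic curves over $K_v$ whose $p$-divisible groups are isomorphic to $E\{p\}$. Only countably many of them belong to curves isogenous to $E$.

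Some restriction on $L$ is also needed, since all ordinary elliptic curves have isomorphic $p$-divisible groups over $\overline K$. For constant ordinary curves this happens already over $\Ks$, so the last sentence of the main theorem cannot hold for all $A$. In Proposition \ref{p:tate}, a hypothesis on $A$ alone would not suffice. Indeed, let $E$ be as above and let $E_0$ be constant and ordinary. Over $\Ks$, the \'etale quotient of $E\{p\}$ embeds in $E_0\{p\}$, although $\Hom_{\Ks}(E,E_0)=0$.

One case is left open by our method. It is the case in which $A$ has a geometric factor with potentially good reduction everywhere, $\bG_A$ is smaller than ${\rm GSp}_{2g}$, and $v$ is not generic for $A$. The isomorphisms \eqref{iso} still exist in this case, but we do not know when they force $V_A$ and $V_B$ to be isomorphic under all of $\bG^\circ$.

\end{document}
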